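# Counting unramified cusp forms on GL(n) over a varying number field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the everywhere unramified cusp forms on $\mathrm{GL}_n$ over a varying number field, as Drinfeld did for $\mathrm{GL}_2$ over function fields. The resulting Weyl law is uniform over all number fields of all degrees, and its smooth form saves the power $D^{n-1-\varepsilon}$ of the discriminant.

## 1. Introduction

The conductor of the $L$-function of a cusp form on $\mathrm{GL}_n$ over a number field $F$ has three factors: the level, the archimedean conductor, and the $n$-th power of the discriminant $D$. Weyl laws have mostly concerned the first two. Lapid and Müller [LM] treated the spectral aspect with a remainder, and Brumley and Milićević [BM] counted the universal family, under a spherical hypothesis when $n\ge3$. Brumley, Lesesvre and Milićević [BLM] then approached power savings for $\mathrm{GL}_2$ over $\mathbb Q$ through test functions of non-compact support. In all of these works the field is fixed.

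The model for [BM] and [BLM], however, is a theorem about the third factor. Drinfeld [Dr] counted the everywhere unramified cusp forms on $\mathrm{GL}_2$ over the function field of a curve of genus $g$ over $\mathbb F_q$, and Yu [Yu] extended this to $\mathrm{GL}_n$. The leading term is $q^{n^2(g-1)+1}$, with $q^{2g-2}$ playing the role of $D$. The analogous problem for number fields is raised in [BM, §1.7].

The closest earlier result is that of Matz [Ma1]. Following Raimbault's work [Ra] on Bianchi groups, she proved the limit multiplicity property for $\mathrm{SL}_2(\mathcal O_F)$ as $F$ runs over fields of fixed signature. Frączyk, Hurtado and Raimbault [FHR] study Benjamini–Schramm convergence for arithmetic quotients of a fixed symmetric space. Here we obtain an asymptotic count for every $n$, with no restriction on the degree, so that the symmetric space itself varies.

### 1.1. Main result

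Fix $n\ge2$. Let $F$ have degree $d$, absolute discriminant $D$ and $r$ archimedean places, and put $d_v=[F_v:\mathbb R]$. A representation or Hecke character is *unramified* if it is spherical at every place, finite or infinite. Let $\mathfrak U_F$ be the set of unramified unitary cuspidal representations of $\mathrm{GL}_n(\mathbb A_F)$, up to twist by unramified unitary Hecke characters. Let $s(\pi)$ be the number of such characters fixing $\pi$.

For $v\mid\infty$, the representation $\pi_v$ is induced from characters $|\cdot|_v^{i\nu_{v,j}}$, $1\le j\le n$. Write $\nu^0_v$ for the projection of $\nu_v\in\mathbb C^n$ to the hyperplane $\sum\nu_j=0$. The real number
$$\lambda(\pi)=\sum_{v\mid\infty}\sum_j(\nu^0_{v,j})^2$$
is the Laplace eigenvalue, suitably normalized and shifted. The Plancherel measure on the real hyperplanes is $\mu=\prod_v\mu_v$, where
$$d\mu_v=\frac1{n!\,\varpi_v^{n-1}}\prod_{i<j}\beta_v(\nu_i-\nu_j)\prod_{i<n}d(\nu_i-\nu_{i+1}).$$
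For real $v$ we take $\beta_v(x)=\frac x{2\pi}\tanh\frac{\pi x}2$ and $\varpi_v=4\pi$. For complex $v$ we take $\beta_v(x)=(\frac x{2\pi})^2$ and $\varpi_v=4\pi^2$. Finally, put
$$\mathscr M_F=D^{(n^2-1)/2}\zeta_F(2)\cdots\zeta_F(n),\qquad N_F(T)=\#\{\pi\in\mathfrak U_F:\lambda(\pi)\le rT^2\}.$$

**Theorem 1.1.** *Fix $n\ge2$ and $0<T_0\le1$. There is $\delta=\delta(n)>0$ such that, for every number field $F$, every $T\ge T_0$ and every $\varepsilon>0$,*
$$\sum_{\pi\in\mathfrak U_F}\frac{e^{-\lambda(\pi)/T^2}}{s(\pi)}=(1+E)\,\mathscr M_F\int e^{-\|\nu\|^2/T^2}d\mu(\nu),\qquad |E|\le\Big(\frac{C_\varepsilon}{T^\delta}\Big)^dD^{1-n+\varepsilon}.\tag{1.1}$$
*Moreover, if $Y=TD^{1/d}$ is at least $Y_0$, then*
$$N_F(T)=\mathscr M_F\,\mu\{\|\nu\|^2\le rT^2\}\,\Big(1+O\Big(\frac1{T^\delta\sqrt{\log Y}}\Big)\Big).\tag{1.2}$$
*The number $Y_0$ and the implied constant depend only on $n$ and $T_0$, and $C_\varepsilon$ depends only on $n,T_0,\varepsilon$.*

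The ratio of the two sides of (1.2) thus tends to $1$ as soon as either the spectral parameter or the root discriminant grows. In particular this covers a fixed small ball of spectral parameters, the regime of [BM, §1.7].

Once $T\ge T_1(n,\varepsilon)$, the relative error in (1.1) is at most $D^{1-n+\varepsilon}$ for *every* number field, including those in infinite class field towers. It also follows from (1.2) that every number field has at least $D^{(n^2-1)/2}$ twist-inequivalent unramified cusp forms with $\lambda(\pi)\le C(n)\,r$.

The factor $D^{1-n}$ is the relative size of the Levi subgroup $\mathrm{GL}_{n-1}\times\mathrm{GL}_1$. We expect it to be optimal, but do not prove this. Nor do we obtain a power of $D$ in the sharp count (1.2): that would give a power saving for the multiplicity of a single eigenvalue, which seems out of reach.

### 1.2. Comments on the proof

As in [BLM], we apply the trace formula to test functions of non-compact support and pass to a sharp count only at the end. No result of [BLM] is used.

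The difficulty is uniformity. Siegel domains depend on the field, and the bounds of [Ma2] for the coefficients of the fine geometric expansion are for fixed degree. We use neither. Instead we truncate by the canonical filtration of Stuhler and Grayson [Gr], as Lafforgue [La] did over function fields and Chaudouard [Ch] did over number fields. The geometric side then counts automorphisms of bounded norm of Euclidean $\mathcal O_F$-lattices. Unipotent automorphisms are counted along their kernel flags by Siegel's mean value formula, in the spirit of Schiffmann [Sc]. The others are reduced to these by comparing the lattice with a nearby lattice over a larger ring of integers.

Recovering the trace formula from its truncations by polynomial interpolation goes back to Arthur [A3]; see also [FM]. The induction on the spectral side follows [LM] and [FLM2].

### 1.3. Structure of the paper

Section 2 treats Hecke characters, and Section 3 fixes measures and test functions. Sections 4 and 5 estimate the geometric and spectral sides. Section 6 deduces Theorem 1.1. Appendix A states the form of the trace formula we use, and Appendix B proves a Tauberian lemma.

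Throughout, $C$ and all implied constants depend only on $n$, and in Section 6 also on $T_0$. The constants $C_\varepsilon$ may further depend on $\varepsilon\in(0,1)$. Their values change from line to line, and none depends on $F$.

## 2. The $\mathrm{GL}_1$ case

Let $\kappa_F$ be the residue of $\zeta_F$ at $1$, let $h_F$ be the class number, and let $w_F$ be the number of roots of unity. Put
$$\mathcal V_m=\mathcal V_m(F)=\kappa_FD^{m^2/2}\zeta_F(2)\cdots\zeta_F(m).$$

**Lemma 2.1.** *We have $\mathcal V_1\gg h_F\ge1$. For $1<s\le2$ we have $(s-1)\zeta_F(s)\le C_\varepsilon^dD^\varepsilon$, and hence $\kappa_F\le C_\varepsilon^dD^\varepsilon$. If $L/F$ is quadratic, then $\kappa_L\le C_\varepsilon^dD_L^\varepsilon\kappa_F$.*

*Proof.* The first claim follows from the class number formula and Zimmert's theorem [Zi] that the regulator is $\gg w_F$.

By its Hadamard product, $s(s-1)$ times the completed zeta function is increasing for $s\ge1$. For $s\le1+\varepsilon$ we compare with its value at $1+\varepsilon$. For $s\ge1+\varepsilon$ we use $\zeta_F(s)\le\zeta(1+\varepsilon)^d$. The same argument applies to the entire function $\zeta_L/\zeta_F$. ∎

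For any $n\ge1$ and any function $h$ of $\nu=(\nu_v)_{v\mid\infty}$, define
$$\Theta_n(h)=\sum_\pi\int_{\mathbb R}h(\nu_\pi+y)\,\frac{dy}{2\pi}.$$
Here $\pi$ runs over unramified unitary cuspidal representations of $\mathrm{GL}_n$ modulo the twists $|\det|^{iy}$, and $y$ is added to every coordinate. For $n=1$ and Schwartz functions $h_v$, Poisson summation on the idele class group gives
$$\Theta_1\Big(\prod_vh_v\Big)=\mathcal V_1\sum_{z\in\mathcal O_F^\times}\prod_{v\mid\infty}\frac1{\varpi_v}\int_{\mathbb R}h_v(y)|z|_v^{-iy}\,dy.\tag{2.1}$$

This lets us pass to twist classes. Write $\mathrm{av}(\nu_v)$ for the mean of the coordinates of $\nu_v$. Given a function $k$ of $\nu^0$ and $a\in\mathbb R^r$, set
$$k_a(\nu)=k(\nu^0)\prod_v\exp\big(-n(\mathrm{av}(\nu_v)-a_v)^2/T^2\big).$$
Let $\mathbb T$ be the compact quotient of $\mathbb R^r$ by the group of $a$ with $\prod_v|z|_v^{ia_v}=1$ for all units $z$.

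**Lemma 2.2.** *The contribution of a class $\pi\in\mathfrak U_F$ to $\Theta_n(k_a)$ is a function of $a\in\mathbb T$. Its mean is $W\,k(\nu_\pi^0)/s(\pi)$, where $W=w_F\mathcal V_1\prod_v\big(\varpi_v^{-1}T\sqrt{\pi/n}\big)$.*

*Proof.* Summing over unramified twists covers the class $s(\pi)$ times. Apply (2.1) to this sum. Averaging over $a$ leaves the units with $|z|_v=1$ for all $v$, which are the roots of unity. ∎

## 3. $\mathrm{GL}_n$ preliminaries

### 3.1. Haar measure normalizations

Let $G=\mathrm{GL}_n$, with its standard maximal compact subgroup $\mathbf K=\mathbf K_f\mathbf K_\infty$. We give $\mathbf K_f$ volume $1$. At infinite places we use $|\det g|_v^{-n}\prod dg_{ij}$, with Lebesgue measure on $\mathbb R$ and twice Lebesgue measure on $\mathbb C$. The map $\log|\det|$ then determines a measure on $G(\mathbb A)^1$, and $[G]=G(F)\backslash G(\mathbb A)^1$ has volume $\mathcal V_n$ [We].

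Vector spaces and unipotent groups carry the measure of covolume $1$. For a standard parabolic subgroup $P=MN$, the Iwasawa decomposition $x=ugk$ gives
$$dx=c_PD^{\dim N/2}\delta_P(g)^{-1}\,du\,dg\,dk,\qquad c_P\le C^d.\tag{3.1}$$

### 3.2. Lattices

Let $\|\cdot\|_v$ be the maximum norm for finite $v$, and the $d_v$-th power of the Euclidean norm for infinite $v$. For $x\in\mathrm{GL}_m(\mathbb A)$, let $E_x$ be $F^m$ with the norms $w\mapsto\|x_v^{-1}w\|_v$. Its subquotients inherit norms. The degree of such a space, with basis $w_1,\dots,w_k$, is $-\sum_v\log\|w_1\wedge\dots\wedge w_k\|_v$.

Thus $\deg E_x=\log|\det x|$, and the underlying Euclidean lattice has covolume $D^{m/2}e^{-\deg E_x+O(d)}$. If $x=ugk$ with $g=(g_i)\in M(\mathbb A)$, the graded pieces of the standard flag are the $E_{g_i}$.

Let $\mu_{\max}$ be the largest ratio $\deg/\dim$ of a nonzero subspace, and $\mu_{\min}$ the smallest such ratio of a nonzero quotient. The height $H(\phi)$ of a nonzero linear map $\phi:E\to E'$ is the product of its local operator norms. Taking exterior powers gives
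$$\deg(E/\ker\phi)\le\deg\phi(E)+\mathrm{rk}(\phi)\log H(\phi),\qquad\log H(\phi)\ge\mu_{\min}(E)-\mu_{\max}(E').\tag{3.2}$$

**Lemma 3.1.** *Let $V$ be an $F$-space of dimension at most $n^2$. Give it an ultrametric norm at each finite place and the $d_v$-th power of a norm at each infinite place. Suppose $\prod_v\|w\|_v\ge\eta$ for all $w\ne0$. Then at most $C^d\max(1,\eta^{-1}\prod_vb_v)^{n^2}$ vectors satisfy $\|w\|_v\le b_v$ for all $v$.*

*Proof.* Write the maximum as $A^d$. Cover the ball at each $v\mid\infty$ by $(CA)^{d_vn^2}$ sets whose diameter is at most $1/(2A)$ times its radius. Two vectors lying in the same set for every $v$ have a difference with $\prod_v\|\cdot\|_v<\eta$, so they are equal. ∎

### 3.3. Test functions

**Definition 3.2.** Let $T\ge1$ and $R\ge1/T$. We call $h=\prod_{v\mid\infty}h_v$ *$(T,R)$-admissible* if each $h_v$ is a symmetric entire function on $\mathbb C^n$ and, for some real numbers $a_v$,
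$$|h_v(x+iy)|\le\exp\big(-\|x-a_v\|^2/T^2+R^2\|y\|^2\big).$$

The Gaussian $g_{T,a}(\nu)=\exp(-\sum_{v,j}(\nu_{v,j}-a_v)^2/T^2)$ is $(T,1/T)$-admissible. The parameters of a unitary cuspidal representation are stable under complex conjugation and satisfy $|\mathrm{Im}\,\nu_{v,j}|\le\frac12$. At such parameters
$$g_{T,a}(\nu)\ge\exp\Big(-\sum_v\|\mathrm{Re}\,\nu_v-a_v\|^2/T^2\Big).\tag{3.3}$$

Let $\varphi_\nu$ be the spherical function. The inverse spherical transform of $h_v$ is [He, Ch. IV, §7]
$$f_v(g)=\frac1{n!\,\varpi_v^n}\int_{\mathbb R^n}h_v(\nu)\varphi_\nu(g^{-1})\prod_{i<j}\beta_v(\nu_i-\nu_j)\,d\nu.\tag{3.4}$$
We always write $f=\mathbf 1_{\mathbf K_f}\otimes\prod_vf_v$. Let $\Omega_v(R)$ be the set of matrices with all singular values in $[e^{-R},e^R]$. Put
$$Q_v=T^{n+d_vn(n-1)/2},\qquad Q_n(T)=\prod_vQ_v.$$

**Lemma 3.3.** *If $h$ is $(T,R)$-admissible, then $f_v=\sum_{k\ge1}f_{v,k}$, where $f_{v,k}$ is smooth, bi-$\mathbf K_v$-invariant and supported in $\Omega_v(2kR)$. Its left-invariant derivatives of order $j\ge0$ along $\mathfrak{sl}_n$ are $\ll_jT^jQ_ve^{-k^2/5n}$.*

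*Proof.* Changing $a_v$ multiplies $f_v$ by a unitary character of the determinant, so we may take $a_v=0$. Write $h_v(\nu)=\int\phi(X)e^{i\langle\nu,X\rangle}dX$. Plancherel's formula on shifted contours gives
$$\|e^{-\langle y,X\rangle}\partial^\gamma\phi\|_2\ll_\gamma T^{n/2}(T+\|y\|)^{|\gamma|}e^{R^2\|y\|^2}.$$
Choose a radial partition of unity $\psi_k$ supported on $k-2\le\|X\|/R\le k$, with $\partial^\gamma\psi_k\ll_\gamma R^{-|\gamma|}\le T^{|\gamma|}$. At each point of this shell some coordinate has modulus at least $(k-2)R/\sqrt n$. The choices $y=\pm ke_j/(2R\sqrt n)$ therefore give
$$\|\partial^\gamma(\phi\psi_k)\|_2\ll_\gamma T^{n/2+|\gamma|}e^{-k^2/5n}.$$
By Cauchy–Schwarz, the Fourier transform $h_{v,k}$ of $\phi\psi_k$ satisfies
$$\int|h_{v,k}(x)|(1+\|x\|/T)^Ndx\ll_NT^ne^{-k^2/5n}.$$

Define $f_{v,k}$ from $h_{v,k}$ by (3.4). The spherical Paley–Wiener theorem gives its support. For real $\nu$, the derivatives of $\varphi_\nu$ of order $j$ are $\ll_j(1+\|\nu\|)^j$, and the density in (3.4) is $\ll(1+\|\nu\|)^{d_vn(n-1)/2}$. The bound follows. ∎

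Since $\Omega_v(2kR)$ has volume $\ll e^{CkR}$, the proof also shows that the series and all its derivatives converge in $L^1$.

## 4. The geometric side

Let $n\ge2$, $S\ge1$ and $R_v\ge1/S$. In this section $f_v$ is any smooth bi-$\mathbf K_v$-invariant function supported in $\Omega_v(R_v)$ with $|f_v|\le1$. We assume that its left-invariant derivatives along $\mathfrak{sl}_n$ of order at most $B=2(n^3+n^2+2)$ are bounded by $S$. Set
$$|\mathbf R|=\sum_vd_v(1+R_v),\qquad\omega=\prod_v\min(1,R_v)^{\alpha d_v},\qquad\Lambda=e^{|\mathbf R|}DS^d,$$
where $\alpha=\alpha(n)\in(0,\frac12]$ is sufficiently small. The distributions $J^t$ and $J=J^0$ are recalled in Appendix A.

**Proposition 4.1.** *We have*
$$\Big|J(f)-\mathcal V_n\sum_{z\in\mathcal O_F^\times}f(z)\Big|\le(C_\varepsilon S^\varepsilon)^de^{C|\mathbf R|}\,\omega\,D^{1-n+\varepsilon}\,\mathcal V_n.$$

By Lemma 3.1, the sum over $z$ has at most $e^{C|\mathbf R|}$ nonzero terms. For the same reason, the $\gamma\in G(F)$ having a conjugate in $\Omega=\mathbf K_f\prod_v\Omega_v(R_v)$ have at most $e^{C|\mathbf R|}$ distinct characteristic polynomials.

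### 4.1. Truncation

For $t\ge0$ let $\mathbf t_j=t(\frac{n+1}2-j)$ and $p(k)=\mathbf t_1+\dots+\mathbf t_k=tk(n-k)/2$. Let $X^t$ be the set of $x\in[G]$ such that $\deg V\le p(\dim V)$ for every subspace $V\subset E_x$.

**Lemma 4.2.** *For $t>|\mathbf R|$, both $\mathrm{vol}([G]\smallsetminus X^t)$ and*
$$\Big|J^t(f)-\int_{X^t}\sum_{\gamma\in G(F)}f(x^{-1}\gamma x)\,dx\Big|$$
*are at most $\Lambda^Ce^{-t}$.*

*Proof.* Unfold the sum over subspaces of dimension $k$. By (3.1), the set where one of them has degree exceeding $p(k)$ has volume at most $C^dD^{n^2}\mathcal V_k\mathcal V_{n-k}e^{-np(k)}$. This proves the first claim.

*The partition.* By [Gr], the degree is supermodular:
$$\deg(V+V')+\deg(V\cap V')\ge\deg V+\deg V'.$$
Moreover, only finitely many subspaces have degree above a given bound. As $p$ is concave, $\deg V-p(\dim V)$ has both properties too. These are all that the Harder–Narasimhan construction uses. So every flag has a unique refinement whose graded pieces are semistable for this modified degree, with slopes strictly decreasing inside each original piece.

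For a standard parabolic subgroup $P_1=M_1N_1$, let $F^1(x)$ indicate that the graded pieces $E_i$ of its flag in $E_x$ are semistable in this sense. Their modified slopes $\ell_i$ are the coordinates of the projection of $H_{P_1}(x)-\mathbf t$ to $\mathfrak a_{P_1}$. In Arthur's notation we have shown that, for each $P$,
$$\sum_{P_1\subset P}\ \sum_{\gamma\in P_1(F)\backslash P(F)}F^1(\gamma x)\,\tau_1^P(H_{P_1}(\gamma x)-\mathbf t)=1.$$
Insert this and (A.1) into the definition of $J^t$. The term $P_1=G$ is the integral over $X^t$. The rest is bounded by
$$\sum_{P_1\subsetneq P_2}\int_{P_1(F)\backslash G(\mathbb A)^1}F^1(x)\,\sigma_1^2(\ell)\,|K_{1,2}(x)|\,dx,\qquad K_{1,2}=\sum_{P_1\subset P\subset P_2}(-1)^{\dim\mathfrak a_P}K_P.\tag{4.1}$$

Fix $x$ in the support of the integrand. We may assume $x=ug\in P_1(\mathbb A)$. Semistability gives
$$\mu_{\max}(E_i)-\mu_{\min}(E_i)\le nt,\qquad\mu_{\min}(E_i)-\mu_{\max}(E_j)\ge\ell_i-\ell_j+t\quad(i<j).\tag{4.2}$$
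The $\ell_i$ decrease inside each block of $P_2$. Let $\theta=\ell_{i_0}-\ell_{i_0+1}$ be the largest gap inside a block. Then $\|\ell\|\ll\theta$, by Appendix A.

*Poisson summation.* Suppose $\gamma\in M_P(F)$ contributes to $K_P(x)$ and is not in $P_1$. It then induces a nonzero map $E_i\to E_j$ of height at most $e^{|\mathbf R|}$, with $i<j$ in one block of $P$. This contradicts (3.2) and (4.2). Hence $\gamma\in P_1(F)$, and Poisson summation on $\mathfrak n_1/\mathfrak n_P$ gives
$$K_P(x)=\sum_{\gamma\in M_1(F)}\ \sum_{\zeta\in(\mathfrak n_1/\mathfrak n_P)(F)^*}\Phi_\gamma(\zeta),\qquad\Phi_\gamma(\zeta)=\int_{\mathfrak n_1(\mathbb A)}f\big(x^{-1}(\gamma+X)x\big)\psi(\zeta(X))\,dX,$$
with $\psi$ the standard additive character. By (3.2), (4.2) and Lemma 3.1, at most $\Lambda^Ce^{n^3t}$ elements $\gamma$ contribute.

In the alternating sum $K_{1,2}$, a functional $\zeta$ cancels unless it is nonzero on some matrix block $(i,j)$ with $i\le i_0<j$. Let $\|\zeta\|_v$ be the norm dual to $X\mapsto\|x^{-1}Xx\|_v$. Among these blocks choose one with $j-i$ maximal, and write $\zeta$ on it as $X\mapsto\mathrm{tr}(\zeta_{ji}X)$.

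Conjugation by $u$ changes a matrix in this block only by terms in blocks on which $\zeta$ vanishes. So $\|\zeta\|_v$ is at least the operator norm of $\zeta_{ji}:E_i\to E_j$. As $\zeta$ vanishes on $\mathfrak n_2$, the indices $i,j$ lie in one block of $P_2$. Thus (3.2) and (4.2) give $\prod_v\|\zeta\|_v\ge e^{\theta+t}$. The same argument gives $\prod_v\|\zeta\|_v\ge1$ for every nonzero $\zeta$ vanishing on $\mathfrak n_2$.

Put $Z(\zeta)=\prod_{v\mid\infty}\max(1,\|\zeta\|_v)$. The integral $\Phi_\gamma(\zeta)$ vanishes unless each finite $\|\zeta\|_v$ is at most the norm of the local different. For such $\zeta$ we have $\prod_v\|\zeta\|_v\le DZ(\zeta)$. For $q\in P_1(F_v)\cap\Omega_v(R_v)$ we have $q+X=q(1+q^{-1}X)$ with $q^{-1}X\in\mathfrak n_1$. We may therefore integrate by parts $B$ times at each infinite place, obtaining
$$|\Phi_\gamma(\zeta)|\le\Lambda^C\delta_{P_1}(g)\,Z(\zeta)^{-B/2}.$$
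Lemma 3.1, applied dyadically at each infinite place, gives $\sum_\zeta Z(\zeta)^{-n^2-1}\le C^dD^{n^2}$. Since $Z(\zeta)\ge e^{\theta+t}/D$ for the surviving $\zeta$, the choice of $B$ yields
$$|K_{1,2}(x)|\le\Lambda^C\delta_{P_1}(g)\,e^{-\theta-t}.$$
By (3.1), Lemma 2.1 and $\|\ell\|\ll\theta$, the sum (4.1) is at most $\Lambda^Ce^{-t}$. ∎

### 4.2. Unipotent contribution

The next lemma will also be applied to extensions of $F$. Let $\mathcal X_m(t)$ be the set of $x\in\mathrm{GL}_m(F)\backslash\mathrm{GL}_m(\mathbb A)$ such that $\deg E_x\ge-t$ and every subspace of $E_x$ has degree at most $t$. Its volume is at most $2t\mathcal V_m$.

**Lemma 4.3.** *Let $m\le n$. Let $b_v\in|F_v^\times|_v$ equal $1$ for almost all $v$, put $b=\prod b_v$, and let $t\ge\max(1,\log b)$. Then*
$$\int_{\mathcal X_m(t)}\#\{\xi\in M_m(F)\text{ nilpotent},\ \xi\ne0:\ \|x^{-1}\xi x\|_v\le b_v\ \forall v\}\,dx\le C_\varepsilon^d\,t^m(b+b^{m^2})D^{1-m+\varepsilon}\mathcal V_m.$$

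*Proof.* Sort the $\xi$ by their flags $V_j=\ker\xi^j$. The graded pieces have dimensions $a_1\ge\dots\ge a_k$, with $k\ge2$. Fix these dimensions, let $P=MN$ be the corresponding parabolic subgroup, and unfold to $P(F)\backslash\mathrm{GL}_m(\mathbb A)$. Now $\xi$ runs over the elements of $\mathfrak n(F)$ whose blocks $\xi_j$ in position $(j,j+1)$ are all injective.

Write $x=ugk'$ with $g=(g_j)$. We have $\deg V_j\le t$. Applying (3.2) to $\xi^j$ gives $\deg(E_x/V_j)\le Ct$, and so $\deg V_j\ge-Ct$. We may therefore restrict to $\big|\log|\det g_j|\big|\le Ct$ for every $j$.

Let $\Phi$ indicate that all entries of an adelic matrix, of any size, are bounded by $b_v$ at every $v$. The set of such entries has measure $\beta=2^{r_1}(2\pi)^{r_2}bD^{-1/2}$, where $(r_1,r_2)$ is the signature of $F$.

Injectivity of the $\xi_j$ implies $[\mathfrak n,\xi]=[\mathfrak n,\mathfrak n]$. Indeed, for $X$ in block $(i,j)$, the $(i,j+1)$ block $X\xi_j$ of $[X,\xi]$ can be chosen freely. The other nonzero blocks lie in an earlier row or further to the right, and one concludes by induction. Orbits of unipotent groups are closed, so the $N$-orbit of $\xi$ is $\xi+[\mathfrak n,\mathfrak n]$. Integrating over $N(F)\backslash N(\mathbb A)$ thus replaces the sum over the blocks $(i,j)$ with $j\ge i+2$ by an adelic integral.

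Recall that $\delta_P(g)=\prod_{i<j}|\det g_i|^{a_j}|\det g_j|^{-a_i}$. Each block with $j\ge i+2$ contributes $\beta^{a_ia_j}$ and cancels its factor of $\delta_P^{-1}$. We then integrate over $g_1,\dots,g_{k-1}$ in turn, using the bound
$$\int|\det g_j|^{-a_{j+1}}|\det g_{j+1}|^{a_j}\sum_{\xi_j}\Phi(g_j^{-1}\xi_jg_{j+1})\,dg_j\le C_\varepsilon^d\,t\,D^{a_j^2/2+\varepsilon}\beta^{a_ja_{j+1}}.\tag{4.3}$$

To prove (4.3), suppose first that $a_j>a_{j+1}$. Siegel's formula says that the mean over $\mathrm{SL}_{a_j}(F)\backslash\mathrm{SL}_{a_j}(\mathbb A)$ of the sum over injective matrices is the adelic integral. It holds because these matrices form one orbit, with complement of codimension at least $2$, and the group and the stabilizer both have Tamagawa number $1$ [We, Ch. III]. So the left side of (4.3) is at most $Ct\,\mathcal V_{a_j}\beta^{a_ja_{j+1}}$, and Lemma 2.1 applies.

If $a_j=a_{j+1}=a$, the left side unfolds to an integral of $\Phi(g)|\det g|^a$ over a subset of $\mathrm{GL}_a(\mathbb A)$ on which $|\det g|\ge e^{-Ct}$. It is therefore at most
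$$C\int_{\mathrm{GL}_a(\mathbb A)}\Phi(g)|\det g|^{a+1/t}dg\le C^db^{a^2}\prod_{i=1}^a\zeta_F(i+1/t)\le C_\varepsilon^d\,tD^\varepsilon b^{a^2}.$$
This proves (4.3).

The last integral, over $g_k$, is at most $Ct\mathcal V_{a_k}$. Including the factor $D^{\dim N/2}$ from (3.1), the total is at most
$$C_\varepsilon^d\,t^k\,b^{\dim N}\kappa_FD^{\frac12\sum a_j^2+\varepsilon}.$$
Finally $\sum a_j^2\le(m-1)^2+1=m^2-2(m-1)$. ∎

### 4.3. Contribution of all non-central elements

**Lemma 4.4.** *For $t>|\mathbf R|$,*
$$\int_{\mathcal X_n(t)}\#\{\gamma\in G(F)\text{ non-scalar}:x^{-1}\gamma x\in\Omega\}\,dx\le C_\varepsilon^de^{C|\mathbf R|}\,\omega\,t^nD^{1-n+\varepsilon}\mathcal V_n.$$

*Proof.* We may fix the characteristic polynomial, which lies in $\mathcal O_F[X]$. Write $\gamma=\sigma+\xi$ for the additive Jordan decomposition.

Suppose first that $\sigma$ is a scalar $z$. At an infinite place the Hilbert–Schmidt norms satisfy
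$$\|x^{-1}\xi x\|_{\rm HS}^2=\|x^{-1}\gamma x\|_{\rm HS}^2-n|z|^2\le n(e^{2R_v}-e^{-2R_v}).$$
Lemma 4.3 applies, with $Ct$ in place of $t$, with $b_v=1$ at finite places, and with $b_v=(C\min(1,R_v)^{1/2}e^{R_v})^{d_v}$ at infinite places. It gives the claim.

From now on $\sigma$ is not scalar. Let $\Delta\in\mathcal O_F\smallsetminus\{0\}$ be the discriminant of its minimal polynomial. For a large integer $C$, put
$$c_v=|\Delta|_v^{-C}\quad(v<\infty),\qquad c_v=\big(e^{Cd_v(1+R_v)}/|\Delta|_v\big)^C\quad(v\mid\infty).$$
Then $c_v\ge1$, and the product formula gives $\prod_vc_v\le e^{C'|\mathbf R|}$. At an infinite place, distinct eigenvalues are at distance at least $1/c_v$.

*Step 1: small radii.* Suppose $R_v<1$. For $u\in[0,1]^{n^2-n}$ let $y(u)=\prod_{i\ne j}(1+u_{ij}e_{ij})$, the product taken in a fixed order. For $g\in G(F_v)$ with the given characteristic polynomial, consider the polynomial of bounded degree
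$$P_g(u)=\|y(u)^{-1}g\,y(u)\|_{\rm HS}^2-n|\det g|^{2/n}\ge0,$$
where $|\cdot|$ is the usual modulus. On the $u_{ij}$-axis its quartic coefficient is $|g_{ji}|^2$. Its quadratic coefficient there is $\|[g,e_{ij}]\|_{\rm HS}^2-2\,\mathrm{Re}(\bar g_{ij}g_{ji})$, and $[g,e_{ij}]$ has the entry $g_{ii}-g_{jj}$. Hence
$$\sup P_g\gg\|g-g_{11}\|_{\rm HS}^2\gg c_v^{-2}.$$

If $y(u)^{-1}gy(u)\in\Omega_v(R_v)$, then $P_g(u)\ll R_v$ and $g\in\Omega_v(C)$. The Remez inequality [BG] states that $|P|\le\eta\sup|P|$ on a subset of the cube of measure $\ll\eta^{1/\deg P}$. So for small $\alpha$ these $u$ have measure $\ll c_v^2R_v^{\alpha d_v}$.

We now translate $x$ on the right by $y(u)$ at every such place and average over $u$. This changes degrees by $O(d)$. It gains the factor $e^{C|\mathbf R|}\omega$, at the cost of replacing $R_v$ by $R_v+C$ and $t$ by $Ct$. It remains to prove the lemma without the factor $\omega$.

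*Step 2: a nearby lattice.* Fix a representative $\sigma$. Write $A=F[\sigma]=\prod L_i$, with $L_i$ a field of degree $e_i$ over $F$. Then $F^n=\bigoplus L_i^{m_i}$, and the centralizer of $\sigma$ is $H=\prod\mathrm{GL}_{m_i}(L_i)$. Note that
$$D_{L_i}\le D^{e_i}|\mathrm N\Delta|\le D^{e_i}e^{C|\mathbf R|}.$$
Our integral equals $\int_{H(F)\backslash G(\mathbb A)}\Psi$, where
$$\Psi(x)=\mathbf 1_{\mathcal X_n(t)}(x)\cdot\#\{\xi\text{ nilpotent}:\ \xi\sigma=\sigma\xi,\ x^{-1}(\sigma+\xi)x\in\Omega\}.$$

Suppose $\gamma=\sigma+\xi$ is counted by $\Psi(x)$. The projector onto its generalized $\rho$-eigenspace is $1-(1-q(\gamma)^n)^n$, where $q(X)=\prod_{\rho'\ne\rho}(X-\rho')/(\rho-\rho')$. It follows that $\sigma$ and $\xi$ have norm at most $c_v$ on $E_x$. So does every element of $A\otimes F_v$ whose eigenvalues have absolute value at most $1$.

At finite $v$, replace the local lattice by its largest sublattice stable under the maximal order of $A\otimes F_v$. At infinite $v$, average the Hermitian form over the maximal compact subgroup of $(A\otimes F_v)^\times$. This changes each norm by a factor at most $c_v$. The result is an orthogonal sum of lattices $E_{h_i}$ over the fields $L_i$.

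Let $x_0\in G(\mathbb A)$ represent the sum of the standard lattices over the $L_i$. We have shown that $x=hx_0y$, with $h=(h_i)\in H(\mathbb A)$ and $\|y^{\pm1}\|_v\le c_v$ for all $v$.

*Step 3: descent.* Let $\mathcal B$ be the set of $y\in G(\mathbb A)$ with $\|y^{\pm1}\|_v\le c_v$ at finite places and $\|y^{\pm1}\|_v\le e^{d_v}c_v$ at infinite places. Counting lattices locally gives $\mathrm{vol}(\mathcal B)\le C^d\prod c_v^C\le e^{C|\mathbf R|}$.

For $x$ in the support of $\Psi$, the set $\{h:x\in hx_0\mathcal B\}$ contains a translate of $\prod_i\big(\mathrm{GL}_{m_i}(\widehat{\mathcal O}_{L_i})\prod_{w\mid\infty}\Omega_w(1)\big)$. It therefore has measure at least $C^{-d}$. By Fubini's theorem,
$$\int_{H(F)\backslash G(\mathbb A)}\Psi\le C^d\int_{\mathcal B}\int_{H(F)\backslash H(\mathbb A)}\Psi(hx_0y)\,dh\,dy.$$

Fix $y\in\mathcal B$. Comparing covolumes, the degree of an $L_i$-subspace in $E_{h_i}$ differs by $O(|\mathbf R|)$ from its degree over $F$ in $E_{hx_0y}$. So all such degrees are at most $Ct$, while $\sum\deg E_{h_i}\ge-Ct$. Thus $h_i\in\mathcal X_{m_i}(Ct)$ over $L_i$.

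Likewise, the components of $\xi$ are bounded on $E_{h_i}$ by numbers $b_w$ independent of $h$ and $y$, with $\prod b_w\le e^{C|\mathbf R|}$. Apply Lemma 4.3 over each $L_i$ and add the zero endomorphism. This bounds our integral by
$$C_\varepsilon^de^{C|\mathbf R|}\,t^n\,D^{\frac12\sum e_im_i^2+\varepsilon}\prod_i\kappa_{L_i}.$$

Since $\sigma$ has at least two eigenvalues, $\sum e_im_i^2\le(n-1)^2+1$. If some $e_i\le2$, Lemma 2.1 gives $\prod\kappa_{L_i}\le C_\varepsilon^de^{C|\mathbf R|}D^\varepsilon\kappa_F$, and we are done. Otherwise $n\ge3$ and $\sum e_im_i^2\le n^2/3\le(n-1)^2$. We then use the upper bound of Lemma 2.1 for each $\kappa_{L_i}$, together with $1\ll\kappa_FD^{1/2}$. ∎

### 4.4. Proof of Proposition 4.1

The count in Lemma 4.4 is invariant under the center. Multiplying $X^t$ by positive real scalars with $-1\le\log|\det|\le0$ gives a subset of $\mathcal X_n(n^2t)$. Hence Lemmas 4.2 and 4.4 give, for $t>|\mathbf R|$,
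$$\Big|J^t(f)-\mathcal V_n\sum_zf(z)\Big|\le C_\varepsilon^de^{C|\mathbf R|}\omega\,t^nD^{1-n+\varepsilon}\mathcal V_n+\Lambda^Ce^{-t}.$$
We have $\omega\ge S^{-d}$ and $D^{1-n}\mathcal V_n\gg1$. So the second term is absorbed by the first for $t\ge t_0=C\log\Lambda$.

The expression inside the absolute value is a polynomial in $t$ of degree less than $n$. Its value at $0$ is a fixed linear combination of its values at $t_0,2t_0,\dots,nt_0$. As $t_0^n\le C_\varepsilon\Lambda^\varepsilon$, the proposition follows. ∎

## 5. The spectral side

For admissible $h$ with inverse transform $f$, put $\Theta_n^{\rm cent}(h)=\mathcal V_n\sum_{z\in\mathcal O_F^\times}f(z)$.

**Proposition 5.1.** *Let $n\ge2$ and let $h$ be $(T,R)$-admissible. Then*
$$|\Theta_n(h)-\Theta_n^{\rm cent}(h)|\le\big(C_\varepsilon T^\varepsilon R^\alpha e^{CR^2}\big)^dD^{1-n+\varepsilon}\,\mathcal V_nQ_n(T).\tag{5.1}$$
*Moreover, for all $n\ge1$, $T\ge1$ and $a\in\mathbb R^r$,*
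$$\Theta_n(g_{T,a})\le C^d\,\mathcal V_nQ_n(T).\tag{5.2}$$

Lemma 3.3 and the count of units after Proposition 4.1 give $|\Theta_n^{\rm cent}(h)|\le(Ce^{CR^2})^d\mathcal V_nQ_n(T)$. So (5.2) follows from (2.1) when $n=1$. When $n\ge2$ it follows from (5.1) with $R=1/T$ and $\varepsilon=\alpha$. We prove (5.1) by induction, assuming (5.2) in all smaller ranks.

### 5.1. Eisenstein and residual contribution

**Lemma 5.2.** *Each expression (A.2) is at most $(C_\varepsilon T^{\varepsilon-1}e^{CR^2})^dD^{1-n+\varepsilon}\mathcal V_nQ_n(T)$.*

*Proof.* Write $M=\prod\mathrm{GL}_{n_i}$. By Mœglin–Waldspurger [MW], each $\sigma_i$ is determined by an unramified cuspidal representation $\tau_i$ of $\mathrm{GL}_{m_i}$, for some $m_i\mid n_i$. Its parameters are those of $\tau_i$, repeated $n_i/m_i$ times with bounded imaginary shifts. In (A.2), every $m_i$ is less than $n$.

The function $\mathbf L(s,\sigma_i\times\tilde\sigma_j)$ is a product of at most $n^2$ bounded real shifts of $\mathbf L(s)=\mathbf L(s,\tau_i\times\tilde\tau_j)$. The latter has order $1$, has at most two poles, satisfies the standard functional equation, and has its zeros $\rho$ in the critical strip [MS]. Its Hadamard product shows that $\mathrm{Re}\,\mathbf L'/\mathbf L(s)$ is $\sum_\rho\mathrm{Re}\,(s-\rho)^{-1}$ minus the same sum over the poles.

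Let $\nu=\nu_\sigma+y$ and $y_0=y_i-y_j$. Evaluate the last identity at $s=3+iy_0$, where the Euler product contributes $O(d)$. Stirling's formula gives
$$\sum_\rho\frac1{1+(y_0-\mathrm{Im}\,\rho)^2}\ll\mathcal L(\nu):=\log D+\sum_v\log(2+\|\nu^0_v\|).$$
The scalar $c_{ij}(s)$ of Appendix A has constant modulus on the imaginary axis, so its logarithmic derivative is real there. Also, $|\mathrm{Re}\,(s-\rho)^{-1}|$ has integral at most $\pi$ on any vertical line. It follows that
$$\int_{|u-y_0|\le C}\Big|\frac{c_{ij}'}{c_{ij}}(iu)\Big|\,du\ll\mathcal L(\nu).\tag{5.3}$$

Put $U(y)=\sum_v\|\mathrm{Re}\,\nu_{\sigma,v}+y-a_v\|^2/T^2$. Then
$$|h(\nu)|\le e^{CR^2d-U(y)},\qquad\mathcal L(\nu)^n\le(C_\varepsilon T^\varepsilon)^dD^\varepsilon e^{U(y)/2}.$$
Moreover $U(y')\le2U(y)+Cd$ whenever $\|y'-y\|\ll1$.

Cut $\mathfrak a_L^*$ into unit cubes. On each cube apply (5.3) to each of the independent linear forms in (A.2), at the point where $U$ is smallest. Then thicken the cube to a unit cube of $\mathfrak a_M^*$. This bounds (A.2) by
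$$(C_\varepsilon T^\varepsilon e^{CR^2})^dD^\varepsilon\sum_\sigma\int_{\mathfrak a_M^*}e^{-U(y)/4}\,dy.$$
By (3.3), the sum is $\ll\sum_{(m_i)}\prod_i\Theta_{m_i}(g_{2T,a})$, to which (5.2) applies. Since $m_i<n$ and $\sum m_i\le n$, we have
$$\prod_i\mathcal V_{m_i}\le C_\varepsilon^dD^{1-n+\varepsilon}\mathcal V_n,\qquad\prod_iQ_{m_i}(2T)\le C^dT^{-d}Q_n(T).$$
The lemma follows. ∎

### 5.2. Proof of Proposition 5.1

Expand each $f_v$ by Lemma 3.3. By the continuity of $J$, we may apply Proposition 4.1 term by term, after dividing $f_{v,k}$ by $CQ_ve^{-k^2/5n}$. We take $R_v=2kR$ and $S=T^B$. At each place
$$\sum_{k\ge1}e^{-k^2/5n+CkR}(2kR)^{\alpha d_v}\ll R^{\alpha d_v}e^{C'R^2}.$$
Hence $|J(f)-\Theta_n^{\rm cent}(h)|$ is bounded by the right side of (5.1). So is $|J(f)-\Theta_n(h)|$, by Lemma 5.2 and the inequality $T^{-1}\le R^\alpha$. ∎

## 6. Proof of Theorem 1.1

### 6.1. The smooth count

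Let $k=\prod k_v$ be a product of symmetric entire functions on the hyperplanes $\sum\nu_j=0$, satisfying the bound of Definition 3.2 with $a_v=0$. Then $k_a$ is $(T,R)$-admissible for every $a$.

By (3.4), the mean of $\Theta_n^{\rm cent}(k_a)$ over $\mathbb T$ is $W\mathscr M_F\int k\,d\mu$, as again only roots of unity survive. Average (5.1) over $\mathbb T$ and use Lemma 2.2. Since $W\ge C^{-d}\mathcal V_1T^r$, we get
$$\Big|\sum_{\pi\in\mathfrak U_F}\frac{k(\nu_\pi^0)}{s(\pi)}-\mathscr M_F\int k\,d\mu\Big|\le\big(C_\varepsilon T^\varepsilon R^\alpha e^{CR^2}\big)^dD^{1-n+\varepsilon}\mathscr M_FT^{-r}Q_n(T).\tag{6.1}$$

From now on $T\ge T_0$, and we apply (5.2), (6.1) and Lemma 2.2 with $T'=2T/T_0$ in place of $T$. We have
$$\prod_v\mu_v\{\|\nu_v\|\le T\}\ge C^{-d}\,T'^{-r}Q_n(T').\tag{6.2}$$
Take $k=\exp(-\sum\nu_{v,j}^2/T^2)$, $R=1/T$ and, as we may, $\varepsilon\le\alpha/2$. This proves (1.1) with $\delta=\alpha/8$.

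### 6.2. The sharp count

Put $\lambda_0=rT^2$ and
$$\mathcal N(\lambda)=\sum_{\lambda(\pi)\le\lambda}\frac1{s(\pi)},\qquad V(\lambda)=\mathscr M_F\,\mu\{\|\nu\|^2\le\lambda\}.$$
The density of $\mu$ is log-concave on a Weyl chamber, and the set $\{(\nu,\lambda):\|\nu\|^2\le\lambda\}$ is convex. By Prékopa's theorem on marginals, $V$ is log-concave. For $u\ge1$ we have $u\le\beta_v(ux)/\beta_v(x)\le u^2$, so scaling gives
$$r\le\lambda V'(\lambda)/V(\lambda)\le n^2r.\tag{6.3}$$

Let $z_0=V'(\lambda_0)/V(\lambda_0)$, which lies in $[T^{-2},n^2T^{-2}]$. With $\lambda=\lambda_0+u/z_0$, define
$$a(u)=e^{-u}\frac{\mathcal N(\lambda)}{V(\lambda_0)},\qquad b(u)=e^{-u}\frac{V(\lambda)}{V(\lambda_0)}.$$
Both are bounded and integrable. Log-concavity gives $b\le b(0)=1$.

By (6.3), $b'\le n^2b\,\lambda_0/\lambda$ for $\lambda>0$. For $0<\lambda\le\lambda_0$, (6.3) also gives $b\le(e^{n^2}\lambda/\lambda_0)^r$, whence $b\le b^{1/r}\le e^{n^2}\lambda/\lambda_0$. Therefore $b'\le C$, independently of $r$.

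With $z=z_0(1+i\tau)$, the Fourier transforms satisfy
$$\hat a(\tau)-\hat b(\tau)=\frac{e^{z\lambda_0}}{(1+i\tau)V(\lambda_0)}\int e^{-z\lambda}\,d(\mathcal N-V)(\lambda).$$
Let $\tau_0=cT^\delta\sqrt{\log Y}$, with $c$ small and $Y_0$ large in terms of $c$. For $|\tau|\le\tau_0$, the function $k=\exp(-z\sum\nu_{v,j}^2)$ satisfies the bound of Definition 3.2 with parameters $T'$ and $R^2=z_0(1+2\tau_0^2)$. Here $R^2\ll c^2\log Y$ and $R^\alpha\ll T^{-7\alpha/8}\log Y$.

Apply (6.1) with $\varepsilon=\alpha/8$, together with (6.2) and $z_0\lambda_0\le n^2r$. For $|\tau|\le\tau_0$ this gives
$$|\hat a(\tau)-\hat b(\tau)|\le\big(CY^{-3\alpha/4+Cc^2}\log Y\big)^d\le Y^{-\alpha/2}\le\tau_0^{-2}.$$
Lemma B.1 now yields $\mathcal N(\lambda_0)=V(\lambda_0)(1+O(1/\tau_0))$.

### 6.3. Removing the weights

Suppose $s(\pi)>1$. Then $\pi$ is fixed by an unramified character of prime order $p\mid n$. This character defines a cyclic extension $L/F$, split at infinity, with $D_L=D^p$. There are at most $h_F$ such extensions.

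By Arthur–Clozel [AC, Ch. 3, §§4–6], $\pi$ is automorphically induced from a cuspidal representation $\Pi$ of $\mathrm{GL}_{n/p}$ over $L$. The representation $\Pi$ is unramified, and its parameters at the places above $v$ together make up $\nu_{\pi,v}$. Apply (5.2) over $L$, and then Lemma 2.1. All these $\pi$ together contribute at most
$$C^dh_FD^{n^2/4+1/6}\,T^{-d}Q_n(T')$$
to $\Theta_n(g_{T',a})$.

We also have $s(\pi)\le n^2$. Indeed, let $\pi'$ be the base change of $\pi$ to the abelian extension cut out by its self-twists. Then $L(s,\pi'\times\tilde\pi')$ has a pole of order $s(\pi)$ at $1$, and for an isobaric representation this order is at most $n^2$.

Now average over $a$ by Lemma 2.2. Use (6.2), the bound $h_F\ll\mathcal V_1$, and the inequality $n^2/4+1/6\le(n^2-1)/2-1/3$. The number of classes with $s(\pi)>1$ and $\lambda(\pi)\le\lambda_0$ is then at most
$$C^dT^{-d}D^{-1/3}V(\lambda_0)\ll Y^{-1/3}V(\lambda_0)$$
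for $Y\ge Y_0$. This proves (1.2) and completes the proof of Theorem 1.1. ∎

## Appendix A. Arthur's trace formula

**The geometric side.** For a standard parabolic subgroup $P$ and compactly supported $f$, put
$$K_P(x)=\sum_{\gamma\in M_P(F)}\int_{N_P(\mathbb A)}f(x^{-1}\gamma ux)\,du,$$
$$J^t(f)=\int_{[G]}\sum_P(-1)^{\dim\mathfrak a_P^G}\sum_{\gamma\in P(F)\backslash G(F)}K_P(\gamma x)\,\hat\tau_P(H_P(\gamma x)-\mathbf t)\,dx.$$
For large $t$ this converges absolutely and is a polynomial of degree less than $n$ [A1, §7], [A2, §2].

The same holds for every $t$. Indeed, the identity in [A2, §2] expresses the integrand at an arbitrary parameter through the integrands for Levi subgroups at one fixed large parameter. The coefficients are the functions $\Gamma'_Q$, which are compactly supported, with polynomial integral, for all values of the parameter. For $\mathrm{GL}_n$, Arthur's distribution $J$ is the value at $t=0$.

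We use the following facts from [A1, §6]. There are characteristic functions $\sigma_1^2$ on $\mathfrak a_{P_1}^G$ with
$$\tau_1^P\,\hat\tau_P=\sum_{P_2\supset P}\sigma_1^2.\tag{A.1}$$
If $P_1=P_2$, then $\sigma_1^2$ vanishes unless $P_1=G$, in which case it equals $1$. If $\sigma_1^2(\ell)\ne0$, then the simple roots of $P_1$ inside $M_2$ are positive on $\ell$, and $\|\ell\|$ is at most a constant times the largest of them.

**The spectral side.** By [FLM1, Corollary 1], $J$ extends continuously to $\mathbf K_f$-invariant functions all of whose derivatives are integrable, and its spectral expansion remains valid for them. Each term of that expansion involves only unitary operators and first derivatives of rank one intertwining operators. Its numerical coefficient depends only on $n$.

For our spherical $f$, these operators act on one-dimensional spaces, by multiplicity one. By the Gindikin–Karpelevich formula, the rank one operator attached to the blocks $i,j$ is a constant multiple of
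$$c_{ij}(s)=\frac{\mathbf L(s,\sigma_i\times\tilde\sigma_j)}{\mathbf L(1+s,\sigma_i\times\tilde\sigma_j)}.$$
Here $\mathbf L$ is the Rankin–Selberg $L$-function, completed by its gamma factors and its power of $D$.

The cuspidal term is $\Theta_n(h)$. The difference $|J(f)-\Theta_n(h)|$ is thus at most $C$ times a sum of boundedly many expressions
$$\sum_\sigma\int_{\mathfrak a_L^*}|h(\nu_\sigma+y)|\prod_{(i,j)\in I}\Big|\frac{c_{ij}'}{c_{ij}}\big(i(y_i-y_j)\big)\Big|\,dy.\tag{A.2}$$
In (A.2):

- $M\subset L$ are Levi subgroups, and $\mathfrak a_L^*\subset\mathfrak a_M^*\subset\mathbb R^n$ are the spaces of vectors constant on their blocks.
- The forms $y_i-y_j$, for $(i,j)\in I$, are coordinates on $\mathfrak a_L^*/\mathfrak a_G^*$.
- $\sigma$ runs over the unramified discrete automorphic representations of $M(\mathbb A)$ that are trivial on the positive real scalars of each block. If $M=G$, only non-cuspidal $\sigma$ occur.

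## Appendix B. Tauberian theorem

The following is a form of the smoothing inequality of Esseen and Ganelius.

**Lemma B.1.** *Let $a,b\ge0$ be bounded integrable functions on $\mathbb R$. Suppose that $e^ua(u)$ is nondecreasing, that $b\le1$, and that $b(u+w)-b(u)\le K_0w$ for $w\ge0$, with $K_0\ge1$. If $|\hat a-\hat b|\le\eta$ on $[-\tau_0,\tau_0]$, with $\tau_0$ larger than an absolute constant, then*
$$\sup|a-b|\ll\eta\tau_0+K_0/\tau_0.$$

*Proof.* Let $\phi=b-a$ and $m=\sup|\phi|$. For $w\ge0$ we have $\phi(u+w)-\phi(u)\le Kw$, with $K=K_0+1+m$.

Choose an even probability density $\psi$ with $\hat\psi$ supported in $[-1,1]$, and choose $A$ with $\int_{|w|>A}\psi\le\frac14$. Put $\psi_0(w)=\tau_0\psi(\tau_0w)$. Fourier inversion gives $|\phi*\psi_0|\le\eta\tau_0$.

If $\phi(u)>0$, then $\phi\ge\phi(u)-2AK/\tau_0$ on $[u-2A/\tau_0,u]$. Evaluating the convolution at the midpoint of this interval gives
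$$\tfrac34|\phi(u)|-2AK/\tau_0-\tfrac14m\le\eta\tau_0.$$
If $\phi(u)<0$, the interval to the right of $u$ gives the same inequality. Hence $m\le2\eta\tau_0+4AK/\tau_0$, and the lemma follows for $\tau_0\ge8A$. ∎
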